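# Arithmetic ball quotients determined by their cohomology algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Siu's theorem, a compact quotient of the complex ball of dimension $n\ge 2$ is determined by its homotopy type, among compact Kähler manifolds and up to complex conjugation. We show that for arithmetic quotients of simplest type the cohomology algebra is virtually enough. Every compact congruence quotient of this type has a congruence cover $X$ such that the compact Kähler manifolds with the same complex cohomology algebra as $X$ are exactly the Galois conjugates of $X$. The proof recovers the Shimura variety from the quadratic relations between theta one-forms.

## 1. Introduction

Let $F\ne\mathbb Q$ be a totally real number field and $E$ a totally imaginary quadratic extension of $F$. Let $V$ be a hermitian space over $E$ of dimension $N=n+1\ge 3$. We assume that $V$ has signature $(n,1)$ at an embedding $\tau_1:E\to\mathbb C$ and is positive definite at the other archimedean places. Write $\mathbb B$ for the ball of negative lines in $V\otimes_{\tau_1}\mathbb C$, and put
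$$G=U(V)(\mathbb A_f),\qquad Sh=U(V)(F)\backslash(\mathbb B\times G),\qquad Sh_K=Sh/K .$$
For a neat compact open subgroup $K\subset G$, the components of $Sh_K$ are smooth projective quotients of $\mathbb B$. They are the compact congruence ball quotients *of simplest type*.

Siu [Siu] proved that a compact Kähler manifold homotopy equivalent to a compact ball quotient $X$ of dimension at least $2$ is biholomorphic to $X$ or to $\overline X$. We ask whether the homotopy type can be replaced by the graded algebra $H^*(X,\mathbb C)$.

The problem of characterizing a variety by its cohomology algebra is classical. For projective space, see [De]. Catanese showed that the integral cohomology ring characterizes complex tori [Ca2], and Debarre, Jiang and Lahoz showed that the rational one does not [DJL]. The theorem of Castelnuovo and de Franchis, as extended in [Ca1], detects fibrations over curves from cup products. For ball quotients, Yau's theorem [Y] recognizes the universal cover from Chern numbers, but does not identify the lattice.

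There is one general obstruction. By étale cohomology, the conjugates of $X$ under $\mathrm{Aut}(\mathbb C)$ have the same complex cohomology algebra as $X$, although their fundamental groups can differ [MS]. Some hypothesis on $X$ is also needed, since all fake projective planes have the algebra of $\mathbb P^2$.

**One-forms obtained as theta series.** To a totally positive hermitian line $L$ one attaches a representation $S(L)$ of $G$ and holomorphic one-forms $\theta_\varphi$ on $Sh$, for $\varphi\in S(L)$. These are the forms of Kazhdan [Kaz], Shimura [Shi] and Borel–Wallach [BW]. Let $\mathcal H$ be their span.

The construction depends on a CM type $\Phi\ni\tau_1$. For $\tau\in\Phi$, moving the signature $(n,1)$ from $\tau_1$ to $\tau$ gives a Shimura variety $Sh^\tau$, with forms $\theta^\tau_\varphi$ indexed by the same spaces $S(L)$.

**Theorem 1.1.** *Let $a_1,a_2$ be linear forms on $\mathcal H$ such that $a_1\wedge a_2$ vanishes on the kernel of the exterior product $\Lambda^2\mathcal H\to H^0(Sh,\Omega^2)$. Suppose that they are linearly independent on the forms attached to some line. Then there are a unique $\tau\in\Phi$ and a unique $x\in Sh^\tau$ with the following property. For every line $L$ there are tangent vectors $u_1,u_2$ at $x$ such that*
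$$a_i(\theta_\varphi)=\theta^\tau_\varphi(u_i)\qquad(\varphi\in S(L)).$$

The only relations we use come from the fact that a product of two theta one-forms is a theta series attached to a hermitian plane; see [Be, Théorème 1.1 and §4]. The same rank two identity is used in [O] to construct algebraic cycles on CM abelian varieties. Theorem 1.1 is an analogue, for gradients of theta functions, of Mumford's description of theta constants by Riemann's relations [Mu]. For the recovery of an abelian variety from such gradients, see [GS].

**Statement of the main result.**

**Theorem 1.2.** *Every compact open subgroup of $G$ contains a neat open subgroup $K$ with the following property. Let $X$ be a component of $Sh_K$ and let $Y$ be a compact Kähler manifold. Then $H^*(Y,\mathbb C)\cong H^*(X,\mathbb C)$ as graded algebras if and only if $Y$ is biholomorphic to a conjugate of $X$ under $\mathrm{Aut}(\mathbb C)$.*

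Nothing is assumed about the fundamental group, Chern classes or Hodge numbers of $Y$. The theorem implies that there are finitely many such $Y$, all of them arithmetic ball quotients. It concerns a cofinal family of levels. We do not prove it for every sufficiently deep level, and we give no bound on the index of $K$.

**Organization of the article.** Section 2 recalls the oscillator representation. In Section 3 we extract from $(a_1,a_2)$ a linear form that satisfies Riemann's relations. Section 4 identifies this form with a point of a Shimura variety and proves Theorem 1.1. In Section 5 we construct a map from $Y$ to a ball quotient of fixed level, lift it to level $K$, and prove Theorem 1.2.

## 2. The oscillator representation

**1. Nearby spaces.** Fix a CM type $\Phi\ni\tau_1$. For $\tau\in\Phi$, let $V^\tau$ have signature $(n,1)$ at $\tau$ and be positive definite at the other archimedean places, with a fixed isometry $V^\tau\otimes\mathbb A_f\cong V\otimes\mathbb A_f$. It defines a ball $\mathbb B^\tau$ and a compact space $Sh^\tau$.

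The varieties $Sh^\tau_K$ are base changes of one projective $E$-scheme, whose geometric components are permuted transitively by the Galois group [Gr]. So, for fixed $K$, **all components of all the $Sh_K^\tau$ are Galois conjugate.**

**2. Theta functions.** For $z\in\mathbb B^\tau$, let $T_z$ be $V^\tau\otimes_{\mathbb Q}\mathbb R$ with the following complex structure. The field $E$ acts by $\bar\tau$ on $z$, by $\tau$ on $z^\perp$, and by $\upsilon$ on the component at $\upsilon\in\Phi\setminus\{\tau\}$. Fix a purely imaginary $\delta\in E$ whose signs make $\mathrm{Tr}\,\delta(\ ,\ )$ a Riemann form on the $T_z$.

The letter $W$ always denotes a totally positive hermitian space over $E$, with $L$ for lines and $P$ for planes. A *frame* of $W$ is an orthogonal decomposition into lines. By the Hasse principle, $L\oplus L\cong L'\oplus L'$ for any two lines.

A *theta function* on $T_z\otimes_EW$ is a holomorphic function fixed by the Heisenberg translations by some lattice of $V^\tau\otimes W$. These functions form the smooth irreducible representation of the Heisenberg group of $V\otimes W\otimes\mathbb A_f$. Fix $z_0\in\mathbb B$ and call this space $S(W)$ when $z=z_0$. Isometries act by composition, and $S(W\oplus W')=S(W)\otimes S(W')$.

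Let $S^*(W)$ be the full dual of $S(W)$. We write the injection $S^*(W)\otimes S^*(W')\to S^*(W\oplus W')$ as a commutative product.

**3. The Fock model.** We split the metaplectic cover as in [Ku], with the following choices.

- On $U(V^\tau)$ we use the $(\dim W)$-th power of a fixed Hecke character. Its infinity type is such that the unitary groups of the positive parts fix the vacuum.
- On $U(W)$ we use a character $\chi$ such that $U(W)(F\otimes\mathbb R)$ fixes the vacuum attached to $V$.

Then $G$ acts on $S(W)$ compatibly with isometries and tensor products, and $U(W)(F)$ acts as in paragraph 2.

Let $V$ have signatures $(r_\upsilon,s_\upsilon)$, and let $V'$ be a space of the same parity with signatures $(r'_\upsilon,s'_\upsilon)$. The group $U(W)(F\otimes\mathbb R)$ acts on the Fock space of $V'\otimes W$ by its natural action on polynomials, multiplied by
$$\prod_{\upsilon\in\Phi}\upsilon(\det)^{\frac12\left((r'_\upsilon-s'_\upsilon)-(r_\upsilon-s_\upsilon)\right)}.\tag{2.1}$$

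A point $x=[z,g]\in Sh^\tau$ identifies $S(W)$ with the theta functions on $T_z\otimes W$, uniquely up to a scalar. Let $\Theta_x\in S^*(W)$ be evaluation at $0$. It is multiplicative in $W$ up to scalars. Its derivatives $\partial_u\cdots\partial_{u'}\Theta_x$ are obtained by applying the theta distribution to Fock vectors, which embeds the Fock space in $S^*(W)$ equivariantly for $U(W)(F)$. In particular, $U(W)(F)$ acts on $\Theta_x$ by $(\tau_1/\tau)\circ\det$.

Theta constants separate the points of the Siegel tower [I, Ch. V]. Hence the line $\mathbb C\Theta_x\subset S^*(L)$ determines $x\in Sh^\tau$.

**4. One-forms and their products.** Let $L=Ee$ and $\varphi\in S(L)$. The gradient $u\mapsto(\partial_{u\otimes e}\Theta_x)(\varphi)$, for $u\in z^\perp$, defines a closed holomorphic one-form $\theta^\tau_\varphi$ on $Sh^\tau$, equivariantly for $G$ [Kaz, Shi, BW]. Its first derivative at $x$ is given by the third derivatives $\partial_u\partial_{u'}\partial_w\Theta_x$, with $u,u'\in z^\perp$ and $w\in z$.

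For $P=L_1\oplus L_2$, the map $\theta^\tau\wedge\theta^\tau:S(P)\to H^0(Sh^\tau,\Omega^2)$ is invariant under $SU(P)(F)$, because the corresponding Fock vectors are.

For $\tau=\tau_1$, normalize $\theta_{\varphi,e}$ to have the value $\partial_{u\otimes e}(g\varphi)(0)$ at $[z_0,g]$. It is $\tau_1$-linear in $e$ and compatible with isometries. If $(e,f)$ is an orthogonal basis of $P$, then
$$\text{the map }\ \varphi\otimes\varphi'\mapsto\theta_{\varphi,e}\wedge\theta_{\varphi',f}\ \text{ on }S(P)\text{ depends only on }e\wedge f\in\Lambda^2P.\tag{2.2}$$
This is immediate at the points $[z_0,g]$, and these are dense in $Sh$.

We regard tangent vectors to $Sh^\tau$ as elements of $S^*(L)$. Let $E^1=U(L)(F)$ be the group of elements of norm one.

**Lemma 2.1.** *The tangent spaces at distinct points of $\bigsqcup_{\tau\in\Phi} Sh^\tau$ meet trivially in $S^*(L)$.*

*Proof.* Let $a=\partial_u\Theta_x\ne0$. The rotation with entries $3/5,\pm4/5$ carries $a\otimes a$ to a fixed combination of $a\otimes a$ and $\Theta_x\wedge\partial_u^2\Theta_x$, with nonzero second coefficient. So $a$ determines the plane spanned by $\Theta_x$ and $\partial_u^2\Theta_x$. These two vectors have $E^1$-weights $\tau_1\tau^{-1}$ and $\tau_1\tau$. Since $\tau\in\Phi$, the plane determines $\tau$, then $\mathbb C\Theta_x$, then $x$. ∎

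## 3. Isotropic pairs

An *isotropic pair* assigns to each nonzero vector $e$ of each line $L$ an element $a(e)=(a_1(e),a_2(e))\in S^*(L)\otimes\mathbb C^2$. It must be $\tau_1$-linear in $e$ and compatible with isometries. For $e\perp f$, the form
$$[e,f]=a_1(e)a_2(f)-a_2(e)a_1(f)$$
must depend only on $e\wedge f$. By (2.2), the forms in Theorem 1.1 give an isotropic pair.

We fix an isotropic pair with $a_1(e),a_2(e)$ linearly independent for some $e$. Since $L\oplus L\cong L'\oplus L'$, they are then independent for every $e$. Let $J_0(L)$ be their span. The following statement is in the spirit of the Kac–Bernstein characterization of Gaussians by rotation invariance.

**Proposition 3.1.** *There are an embedding $\tau:E\to\mathbb C$ and nonzero forms $\Theta_L\in S^*(L)$ with the following property. For every $W$, the two subspaces*
$$\mathbb C\prod_i\Theta_{L_i}\qquad\text{and}\qquad\sum_iJ_0(L_i)\prod_{j\ne i}\Theta_{L_j}$$
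*of $S^*(W)$ are independent of the frame $(L_i)$, and $U(W)(F)$ acts on the first by $(\tau_1/\tau)\circ\det$.*

### 3.1. Finiteness

The *support in $W$* of a subspace $M\subset S^*(W\oplus W')$ is the span of the forms $\mu(\,\cdot\otimes\varphi')$, for $\mu\in M$ and $\varphi'\in S(W')$. Taking supports is transitive and commutes with products of subspaces.

A *family* $J$ assigns to each line a subspace $J(L)\subset S^*(L)$, compatibly with isometries. Let $L_\pm\subset L\oplus L$ be the diagonal and the antidiagonal. Define $J^+(L)$ to be the support of $J(L_+)J(L_-)$ in the first summand, or equivalently in the second. We say that $J$ *moves into* $J'$ if
$$J(L_1)J(L_2)\subset J'(L_1')J'(L_2')$$
for any two frames $(L_1,L_2)$ and $(L_1',L_2')$ of a plane.

**Lemma 3.2.** *The family $J_0^+$ is finite-dimensional and contains $J_0$, and $J_0$ moves into $J_0^+$.*

*Proof.* For four orthogonal vectors we have the Plücker identity
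$$[f_1,f_2][f_3,f_4]-[f_1,f_3][f_2,f_4]+[f_1,f_4][f_2,f_3]=0.$$
Write $i\pm j$ for $e_i\pm e_j$. When $e_i,e_j$ are orthogonal of equal norm, let $c_{ij}$ be the product $a(i+j)a(i-j)$, with coefficients projected to $\mathrm{Sym}^2\mathbb C^2$. It is skew in $(e_i,e_j)$ and even in each of them. The invariant quadratic form on $\mathrm{Sym}^2\mathbb C^2$ gives
$$\langle c_{12},c_{34}\rangle=[1+2,3+4][1-2,3-4]+[1+2,3-4][1-2,3+4].$$

Take $e_1,\dots,e_4$ orthogonal of equal norm. The Plücker identity for $1+2+3+4$, $1+2-3-4$, $1-2+3-4$, $1-2-3+4$ becomes, by isotropy,
$$[1+2,3+4][1-2,3-4]-[1+3,2+4][1-3,2-4]+[1+4,2+3][1-4,2-3]=0.$$
Adding the same identity with $e_4$ replaced by $-e_4$, we get
$$\langle c_{12},c_{34}\rangle=\langle c_{13},c_{24}\rangle-\langle c_{14},c_{23}\rangle.\tag{3.1}$$

In an orthonormal basis of $\mathrm{Sym}^2\mathbb C^2$, the components of $c_{12}$ are three linearly independent skew forms $c^1,c^2,c^3$ on $S(L)$. Identity (3.1) says that
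$$\sum_kc^k(\varphi,\varphi')\,c^k=\sum_kc^k(\cdot,\varphi)\wedge c^k(\cdot,\varphi').$$
The left sides span the same space as the $c^k$, so each $c^k$ has finite rank. Now $J_0(L_+)J_0(L_-)$ is spanned by the $c^k$ and $[e_1,e_2]$. This proves the first two assertions.

Next let $(e_1,e_2)$ be any orthogonal basis of a plane $P$, and let $(e_3,e_4)$ be its copy in the second summand of $P\oplus P$. Up to a scalar, $\beta=[1+3,2+4][1-3,2-4]$ does not depend on the basis. Its support in the first summand lies in $J_0^+(Ee_1)J_0^+(Ee_2)$. By the Plücker identity,
$$2\beta=\langle c_{13},c_{24}\rangle+4[e_1,e_3][e_2,e_4].$$
Evaluating on odd theta functions in the factors $3$ and $4$ kills the first term, and shows that the support contains $J_0(Ee_1)J_0(Ee_2)$. Comparing two bases gives the last assertion. ∎

**Lemma 3.3.** *If $J$ and $J^+$ are finite-dimensional, so is $J^{++}$. If $J$ moves into $J'$, then $J^+$ moves into $J'^+$.*

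*Proof.* Let $\epsilon_\pm=\epsilon_1\pm\epsilon_2\in\mathbb Q^2$, and arrange the four summands $L\otimes\epsilon_i\otimes\epsilon_j$ of $L^4$ in a square. Then $J^{++}(L)$ is the support, in the summand $(1,1)$, of the finite-dimensional space
$$M=\prod_{\pm,\pm}J(L\otimes\epsilon_\pm\otimes\epsilon_\pm).\tag{3.2}$$
Since $M\subset\prod_{i,\pm}J^+(L\otimes\epsilon_i\otimes\epsilon_\pm)$, its support $M'$ in the first row is finite-dimensional. By symmetry, the elements of $M$ have finite rank as bilinear forms between the two columns. Hence the elements of $M'$ have finite rank between the two summands of the row, and $J^{++}(L)$ is finite-dimensional.

For the second assertion, apply the hypothesis to the diagonal and the antidiagonal of $P\oplus P$. Multiply the two inclusions and take supports in the first summand. ∎

Put $J_{k+1}=J_k^+$ and $\mathcal J(L)=\bigcup_kJ_k(L)$. The $J_k$ are finite-dimensional and increasing, and $J_k$ moves into $J_{k+1}$. Any two frames of $W$ are joined by a bounded number of changes of frame inside planes. Therefore
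$$\mathcal J(W)=\prod_i\mathcal J(L_i)$$
is independent of the frame, and is a union of finite-dimensional representations of $U(W)(F)$.

### 3.2. Proof of Proposition 3.1

Fix $L$ and write $\mathcal J=\mathcal J(L)$. The group $SU(L^4)(F)$ has no proper noncentral normal subgroup [PR, Theorem 9.5]. By superrigidity [Ma, Ch. VIII, Theorem B], its finite-dimensional representations are therefore restrictions of algebraic representations of $\prod_{\upsilon\in\Phi}SL_4(\mathbb C)$.

So this product acts on $\mathcal J^{\otimes4}$. Let $R_{ij}$ be the root operators of the diagonal $SL_4(\mathbb C)$. Each is obtained by letting one locally nilpotent operator $R$ on $\mathcal J\otimes\mathcal J$ act in the factors $(i,j)$.

*A Weyl algebra.* For $b\in J_0=J_0(L)$ and $\varphi\in S(L)$, define operators on $\mathcal J$ by
$$A_{\varphi,b}=(1\otimes\varphi)R(\,\cdot\otimes b),\qquad B_{\varphi,b}=(\varphi\otimes1)R(b\otimes\cdot\,).$$
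Contract the relations $[R_{12},R_{13}]=[R_{13},R_{23}]=0$ and $[R_{12},R_{23}]=R_{13}$. We find that the $A$'s commute with each other, that the $B$'s commute with each other, and that
$$[R,A\otimes1]=[R,1\otimes B]=0,\qquad[B\otimes1,R]=1\otimes B,\qquad[R,1\otimes A]=A\otimes1,\tag{3.3}$$
$$[B_{\varphi,b},A_{\varphi',b'}]=(\varphi\otimes\varphi')R(b\otimes b')=\varphi(A_{\varphi',b'}b)=\varphi'(B_{\varphi,b}b').\tag{3.4}$$

Let $\mathcal J'$ be the subspace generated from $J_0$ by these operators. Let $\mathcal A$ and $\mathcal B$ be the spans of their restrictions to $\mathcal J'$. By (3.4), the commutator is a scalar pairing of finite rank between $\mathcal B$ and $\mathcal A$. An element of either radical is central and kills $J_0$, so it is zero. Thus $\mathcal A$ and $\mathcal B$ are finite-dimensional and dual to each other.

For dual bases we have $R=\sum A_k\otimes B_k$ on $\mathcal J'\otimes\mathcal J'$. Indeed, the two sides agree on $J_0\otimes J_0$ by (3.4), and both satisfy (3.3).

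*The vacuum.* Let $Z\subset\mathcal A^*=\mathcal B$ be the support of the finitely generated module $\mathrm{Sym}(\mathcal A)J_0$. Define $Z'\subset\mathcal B^*=\mathcal A$ likewise. A power of $R$ kills $J_0\otimes J_0$, so the pairing vanishes on $Z\times Z'$.

Let $\mathcal B_0$ be the span of $Z$ and $\mathcal A_0$ its annihilator. Then $\mathcal A_0$ vanishes on $Z$ and $\mathcal B_0$ vanishes on $Z'$. By the Nullstellensatz, the Lagrangian subspace $\mathcal A_0\oplus\mathcal B_0$ acts nilpotently on $J_0$, hence locally nilpotently on $\mathcal J'$. The algebraic Stone–von Neumann theorem gives $\mathcal J'=\mathbb C[s]\otimes\Omega$, where $\Omega$ is the joint kernel of this Lagrangian.

In adapted bases, each pair $(A_k,B_k)$ is $(s_k,\partial_k)$ or $(-\partial_k,s_k)$. Hence $R_{12}$ and $R_{21}$ kill $\Omega\otimes\Omega$, and $R_{12}-R_{21}=\sum_k(s_k\partial'_k-s'_k\partial_k)$. Rational rotations therefore fix $\Omega\otimes\Omega$ and act on the variables $(s,s')$ by substitution. The rotation through a right angle swaps the two factors, up to the action of $-1\in E^1$ on one of them. It follows that $\Omega$ is a line $\mathbb C\Theta_L$.

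*The $a_i$ are linear in $s$.* Write $a_1=p\,\Theta_L$ and $a_2=q\,\Theta_L$. The nonzero polynomial $\Delta=p(s)q(s')-q(s)p(s')$ is rotation invariant. It vanishes for $s=s'$, hence on all proportional pairs. So $p/q$ is homogeneous of degree $0$.

The connected rotation group preserves each irreducible factor of $\Delta$ up to a scalar, so no such factor depends on $s$ alone. Thus $p$ and $q$ are coprime, and homogeneous of the same positive degree. Separating bidegrees in $(R_{12}-R_{21})\Delta=0$ gives
$$p(s)\sum_ks_k(\partial_kq)(s')=q(s)\sum_ks_k(\partial_kp)(s').$$
So $p$ divides a nonzero linear form, and $p,q$ are linear.

*Weights.* The group $E^1$ normalizes $\mathcal A,\mathcal B,\mathcal A_0,\mathcal B_0$. It acts semisimply on $\mathcal A$ with weights in $\Phi$, and on $\mathcal B$ with weights in $\bar\Phi$. Since $a_1$ and $a_2$ have the same weight $\tau_1$, the operators $p$ and $q$ have a common weight $\tau_L$, which is an embedding of $E$. Then $\Theta_L$ has weight $\tau_1/\tau_L$.

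By (3.2), $J^{++}(L)$ is a support of the image of $J(L)^{\otimes4}$ under an element of $SO_4(\mathbb Q)$. That group preserves $(\mathbb C[p,q]\Theta_L)^{\otimes4}$. Hence $\mathcal J(L)=\mathbb C[p,q]\Theta_L$.

The centre $E^1$ thus has weights $\tau_1^2\tau_L^{\,j}$, $j\ge-2$, on $\mathcal J(L\oplus L)$. Since $L\oplus L\cong L'\oplus L'$, the embedding $\tau=\tau_L$ does not depend on $L$.

The two subspaces in the proposition are the weight spaces of the centre in $\mathcal J(W)$ for $(\tau_1/\tau)^{\dim W}$ and $(\tau_1/\tau)^{\dim W}\tau$. So they are independent of the frame. The character on the first is as stated, because the groups $U(L)(F)$ generate $U(W)(F)$. ∎

## 4. Riemann's relations

### 4.1. A local lemma

We use Howe duality [GT, Mi]. For a representation $\sigma$ of one member of a dual pair, write $\Theta(\sigma)\otimes\sigma$ for the maximal $\sigma$-isotypic quotient of the oscillator representation $\omega$. The next argument follows Li [Li].

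**Lemma 4.1.** *Let $v$ be a finite place and $\dim W\ge2N+2$. Let $\pi\otimes\sigma$ be an irreducible quotient of $\omega_v$, where $\pi$ and $\sigma$ are unitary representations of $G_v=U(V_v)$ and $U(W_v)$. Then $\Theta(\sigma)=\pi$.*

*Proof.* The space $W_v$ has an isotropic subspace of rank $N$. In the corresponding mixed model, $\omega_v=\mathcal S(V_v^N)\otimes\omega_0$. The centre of the unipotent radical acts through the Gram matrix of a point of $V_v^N$. Let $\beta$ be the Gram matrix of a basis, and write $M_\beta$ for the twisted coinvariants of a module $M$.

The bases with Gram matrix $\beta$ form one free $G_v$-orbit, so $(\omega_v)_\beta=C_c^\infty(G_v)\otimes\omega_0$. Hence $\Theta(\pi)_\beta=\pi^\vee\otimes\omega_0$, up to a character. This is irreducible under the Jacobi group generated by $U(\beta)$ and the unipotent radical.

We claim that $\sigma_\beta\ne0$. On $\omega_v\otimes\pi^\vee$ consider the hermitian form
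$$\int_{G_v}\langle g\varphi,\varphi'\rangle\langle gf,f'\rangle\,dg.$$
The integral $\int_{G_v}\int_{V_v^N}\|\varphi(g^{-1}y)\|\,\|\varphi'(y)\|\,dy\,dg$ converges, at split and nonsplit places alike. Indeed, in each Cartan coordinate the inner integral decays with exponent $N$, while the Haar measure grows with exponent at most $N-1$.

The form is nonzero on functions supported near a basis. The quotient by its radical is a quotient of $\Theta(\pi)$ and is its own hermitian dual. It maps onto $\sigma$, so it also contains $\sigma$. By dominated convergence, a nonzero vector of this copy of $\sigma$ pairs nontrivially with a function supported on the open set of bases. All Gram matrices of bases are equivalent, so $\sigma_\beta\neq0$.

Thus $\sigma_\beta=\pi^\vee\otimes\omega_0$. A nonzero map $\omega_v\to\sigma$ is onto, so it is nonzero on twisted coinvariants. Therefore $\Theta(\sigma)^*$ embeds in $\mathrm{Hom}_{U(\beta)}(C_c^\infty(G_v),\pi^\vee)$, whose smooth part is irreducible. ∎

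### 4.2. Solutions of Riemann's relations

**Proposition 4.2.** *Let $\tau$ be an embedding of $E$ and put $\xi=(\tau_1/\tau)\circ\det$. Let $0\ne\Theta\in S^*(L)$, and suppose that $U(L^m)(F)$ acts on $\Theta^{\otimes m}$ by $\xi$ for every $m$. Then $\tau\in\Phi$, and $\Theta$ is a multiple of $\Theta_x$ for some $x\in Sh^\tau$.*

*Proof.* Take $W=L^m$ with $m\ge2N+3$ odd. Let $\mathcal F$ be the space of automorphic forms on $U(W)$ of archimedean type $\xi$. For an irreducible representation $\sigma$ of $U(W)(\mathbb A_f)$, put $M_\sigma=\mathrm{Hom}(\sigma,\mathcal F)$.

By Frobenius reciprocity, the $\xi$-eigenforms in $S^*(W)$ are the equivariant maps $S(W)\to\mathcal F$. So they are the linear forms on the quotient
$$Q=\bigoplus_\sigma\Theta(\sigma)\otimes M_\sigma^*$$
of $S(W)$. By hypothesis $Q\ne0$.

Let $\sigma\subset\mathcal F$ be irreducible with $\Theta(\sigma)\ne0$. We show that $\tau\in\Phi$ and that $\sigma$ has a nonzero global theta lift to $U(V^\tau)$. As in [BMM], we use a pole of its $L$-function.

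By [Lab, Corollaire 5.3], $\sigma$ has a weak base change $\boxplus_i\,\mu_i[d_i]$ to $GL_m(\mathbb A_E)$. Here $\mu_i$ is unitary cuspidal and $\mu_i[d_i]$ is the associated Speh representation. At almost every split place $w$, the Satake parameter contains $\chi_w|\cdot|^{(m-N-1)/2}$, by the explicit local correspondence [Mi].

The exponents of $\mu_{i,w}$ are less than $1/2$ in absolute value, by the Jacquet–Shalika bound. So some $d=d_i$ is at least $m-N$. As $d>m/2$, this $\mu_i$ is a character and the other $d_j$ are at most $N$. It follows that $\mu_{i,w}=\chi_w$ at almost all split places, so $\mu_i=\chi$.

Hence $L^S(s,\sigma\times\chi^{-1})$ has its rightmost pole at $s=(d+1)/2$. Such a pole implies that $\sigma$ has a nonzero theta lift, with splitting character $\chi$, to a hermitian space $V'$ of dimension at most $m-d\le N$ [JW, Theorem 3.1; Wu].

At a finite place, the first occurrences of $\sigma_v$ in the two Witt towers have sum $2m+2$ [SZ]. So $V'_v$ and $V_v$ lie in the same tower.

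At infinity, write $\xi=\prod_{\upsilon\in\Phi}\upsilon(\det)^{e_\upsilon}$. Since $\dim V'<m$, the only character of $U(m)$ occurring in the natural action on Fock polynomials is the trivial one. By (2.1),
$$r'_\upsilon-s'_\upsilon=r_\upsilon-s_\upsilon+2e_\upsilon .$$
The left side is at most $\dim V'\le N$. This excludes $\tau\in\bar\Phi$. For $\tau\in\Phi$ it gives $r'_\upsilon-s'_\upsilon=N$ for $\upsilon\ne\tau$, and $r'_\tau-s'_\tau=N-2$. Since $F\neq\mathbb Q$, we get $\dim V'=N$ and $V'\cong V^\tau$.

The $\xi$-isotypic part of the Fock space is generated by the vacuum under the Lie algebra of $U(V^\tau)$. So some function $h\mapsto\Theta_x(h\varphi)$ is not orthogonal to $\sigma$.

The lift is unitary, since $V^\tau$ is anisotropic. By Lemma 4.1 and Howe duality, the nonzero $\Theta(\sigma)$ occurring in $Q$ are irreducible and pairwise inequivalent $G$-modules.

The common kernel of the $\Theta_x$ in $Q$ is a $G$-submodule. If it were nonzero, it would contain $\Theta(\sigma)\otimes\mu$ for some $0\ne\mu\in M_\sigma^*$. The copy of $\sigma$ orthogonal to $\ker\mu$ would then be orthogonal to all the functions $h\mapsto\Theta_x(h\varphi)$, which we have just excluded. So this kernel is zero.

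It follows that a homogeneous polynomial of degree $m$ on $S^*(L)$ that vanishes at all $\Theta_x$ also vanishes at $\Theta$. Multiplying by linear forms extends this to all degrees.

Now let $\Sigma\subset S(L)$ be finite-dimensional, and so large that $\Theta$ and all $\Theta_x$ are nonzero on it. The image of $Sh^\tau$ in $\mathbb P(\Sigma^*)$ is a projective variety, so it contains $\Theta|_\Sigma$. Letting $\Sigma$ grow and using the compactness of $Sh^\tau$, we obtain $x$. ∎

### 4.3. Proof of Theorem 1.1

We prove the theorem for any isotropic pair as in Section 3. By Propositions 3.1 and 4.2, $\Theta_L$ is a multiple of $\Theta_x$ for some $x=[z,g]\in Sh^\tau$. The point is the same for all lines, because $L\oplus L\cong L'\oplus L'$.

Realize $L$ as the diagonal of $L'\oplus L'$. Evaluation at $0$ in the antidiagonal factor is the multiplication of theta functions $S(L')\otimes S(L')\to S(L)$. The second subspace in Proposition 3.1 is independent of the frame. So each $a\in J_0(L)$ kills every product of two theta functions that vanish at $0$.

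These products span all elements of $S(L)$ that vanish to order two at $0$. Indeed, if $M$ is ample on an abelian variety and $I$ is the ideal of the origin, then
$$H^0(I\otimes M^j)^{\otimes2}\to H^0(I^2\otimes M^{2j})$$
is onto for large $j$. Multiplying the period lattice by $k$ replaces $M$ by $M^{k^2}$.

So $a$ is a differential operator of order at most one at the origin. Its weight relative to $\Theta_x$ is $\tau$. Hence $a=\partial_u\Theta_x$ with $u$ in the $\tau$-eigenspace $z^\perp$ of $T_z$. Uniqueness is Lemma 2.1. ∎

## 5. Kähler manifolds with the cohomology of a ball quotient

### 5.1. Jets

Choose an integer $\nu>0$ such that $-\nu$ is a square in $\mathbb Q_p$ for all $p$ ramified in $E$. We shall use the lines $\langle1\rangle,\langle\nu\rangle$ and the planes $\langle1,1\rangle,\langle1,\nu\rangle$. For every prime $p$, one of these planes is isotropic at all places above $p$.

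Fix an $\widehat{\mathcal O}_E$-lattice $\Lambda\subset V\otimes\mathbb A_f$ on which the symplectic forms of both lines are even. For either line, let $S[k]\subset S(L)$ be the finite-dimensional space fixed by the translations by $k\Lambda$. It is a tensor product over the rational primes. For a finite set of primes $\mathcal P$, write $S[k]=S[k]^{\mathcal P}\otimes S[k]_{\mathcal P}$ for the factors outside and inside $\mathcal P$.

**Lemma 5.1.** *There is a constant $C$ with the following property. Suppose that $\mathcal P$ contains the prime factors of $d$ and none of those of $k$, and that $k\ge Cd$. Let $x=[z,g]\in Sh^\tau$, and let $\mathcal D$ be the space of constant coefficient differential operators of order at most $3$ on $T_z$. Then the map*
$$S[d]_{\mathcal P}\otimes\mathcal D\to(S[k]^{\mathcal P})^*,\qquad\psi\otimes\partial\mapsto(\partial\Theta_x)(\,\cdot\otimes\psi),$$
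*is injective.*

*Proof.* The space $S[kd]$ is the space of sections of a line bundle on the abelian variety with lattice $kd\Lambda$. The algebra $\mathrm{End}\,S[d]_{\mathcal P}$ is spanned by Heisenberg translations by points of $kd^{-1}\Lambda^\vee/kd\Lambda$. So it suffices to show that the bundle separates $3$-jets at all these points simultaneously.

The points form the kernel of an isogeny. If $e\Lambda^\vee\subset\Lambda$, the class of the bundle is the pull-back of $(k/de)^2$ times an integral polarization. Integral polarizations of abelian varieties have Seshadri constant at least $1$ [Laz, §5.3]. So the Seshadri constant along the kernel is at least $(k/de)^2$. Once this exceeds $\dim T_z+3$, Kawamata–Viehweg vanishing gives the result. ∎

In particular, for $k\ge C$ the forms $\theta^\tau_\varphi$, $\varphi\in S[k]$, realize every $1$-jet of a closed holomorphic one-form at every point.

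**Lemma 5.2.** *Let $f$ be a holomorphic map from a connected manifold $Y$ to a ball, and let $h_j:TY\to f^*T\mathbb B^\tau$ be finitely many holomorphic bundle maps. Suppose that $\sum_j\alpha_j\circ h_j$ is closed for all tuples $(\alpha_j)$ in some space of tuples of closed holomorphic one-forms. Suppose that these tuples realize all possible $1$-jets at every point. If one of $df$, $h_j$ has rank at least $2$ somewhere, then the other is a constant multiple of it.*

*Proof.* In coordinates on the ball, the hypothesis gives $dh_j^k=0$ and $df^i\wedge h_j^k+df^k\wedge h_j^i=0$. These conditions are symmetric in $df$ and $h_j$.

Suppose that $df^1\wedge df^2\ne0$. The equations with $i,k\le2$ give $h_j^1=c\,df^1$ and $h_j^2=c\,df^2$ for a function $c$. The remaining ones give $h_j=c\,df$. Finally $dc\wedge df^1=dc\wedge df^2=0$, so $c$ is constant. ∎

We now fix some data, for both lines and both planes.

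- By strong approximation, choose a finite set $\Gamma\subset SU(P)(F)$ that generates a dense subgroup of $SU(P)(\mathbb Z_\ell)$ for almost all $\ell$.
- Choose an integer $D$ divisible by $2\nu$, by the exceptional primes $\ell$, and by the primes where the data are ramified or $\Lambda$ is not self-dual. We also require that $\Gamma$ and a fixed isometry $\langle1,1\rangle\cong\langle\nu,\nu\rangle$ carry $S[k]\otimes S[k]$ into $S[kD]\otimes S[kD]$ for all $k$.
- Let $\ell_1<\ell_2<\cdots$ be the primes not dividing $D$ that are represented by both $i^2+j^2$ and $i^2+\nu j^2$. Put $\ell_0=1$. By Chebotarev's theorem the ratios $\ell_{r+1}/\ell_r$ are bounded. Choose a power $k_0$ of $D$ with $k_0\ell_r\ge CD\ell_{r+1}$ for all $r\ge0$.
- Inside the given compact open subgroup, choose a neat open subgroup $K_1=\prod_pK_{1,p}$ that preserves $\Lambda$, such that each $K_{1,p}$ acts trivially on $S[k_0]_p$.

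### 5.2. A map at fixed level

Let $X$ be a component of $Sh_K$ and $Y$ a connected compact Kähler manifold. We say that a linear map $\lambda:H^0(X,\Omega^1)\to H^0(Y,\Omega^1)$ is *admissible* if the following two conditions hold.

1. If $\sum\alpha_j\wedge\alpha_j'=0$, then $\sum\lambda\alpha_j\wedge\lambda\alpha'_j=0$.
2. For each of the two lines, the forms $\lambda\theta_\varphi$ with $\varphi\in S[k_0]$ span a space of dimension greater than $n$, and two of them have nonzero product.

**Proposition 5.3.** *There is an open subgroup $K'\subset K_1$ with the following property. If $K\subset K'$ and $\lambda$ is admissible, there are $\tau\in\Phi$, a holomorphic map $f:Y\to Sh^\tau_{K_1}$ and constants $c_L\ne0$ such that, for both lines,*
$$\lambda\theta_\varphi=c_L\,f^*\theta^\tau_\varphi\qquad(\varphi\in S[k_0]).$$

*Proof.* Choose finite-dimensional spaces $\Sigma_L\supset S[k_0]$ for the two lines. Consider the pairs of points of $\bigsqcup Sh^\tau$ whose tangent spaces meet nontrivially in $\Sigma_L^*$. Their image in $(\bigsqcup Sh^\tau_{K_1})^2$ is Zariski closed. By Lemma 2.1 and compactness, these images decrease to the diagonal as $\Sigma_L$ grows. So we may choose $\Sigma_L$ for which the image is the diagonal.

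Let $\mathcal Z\subset\prod_L\mathrm{Gr}_2(\Sigma_L^*)$ be the set of pairs of planes tangent at a common point of $\bigsqcup Sh^\tau$. It is projective. By the choice of $\Sigma_L$, it has a map to $\bigsqcup Sh^\tau_{K_1}$ with Zariski closed graph.

Isotropic pairs are the solutions of a system of linear and quadratic equations in countably many variables. By §4.3, every solution of rank two on both $\Sigma_L$ defines a point of $\mathcal Z$. The Nullstellensatz holds for countably generated $\mathbb C$-algebras, so finitely many of the equations already imply this. Let $K'$ fix the $\Sigma_L$ and all vectors occurring in these equations.

If $\lambda$ is admissible, evaluating the forms $\lambda\theta_{\varphi,e}$ on a general pair of tangent vectors to $Y$ solves these finitely many equations. We obtain a meromorphic map $\mathrm{Gr}_2(TY)\dashrightarrow\mathcal Z$, and then a meromorphic map to some $Sh^\tau_{K_1}$. The target contains no rational curve. So the map is holomorphic and constant on the fibres of $\mathrm{Gr}_2(TY)\to Y$. This gives $f$.

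By construction, $\lambda\theta_\varphi=\theta^\tau_\varphi\circ h_L$ for $\varphi\in S[k_0]$, where $h_L$ is a bundle map of generic rank at least $2$. Lemma 5.2 shows that $df$ is a constant multiple of $h_L$. If $f$ were constant, these forms would span at most $n$ dimensions. So the multiple is nonzero. ∎

### 5.3. Raising the level

**Proposition 5.4.** *There is an open subgroup $K\subset K'$ such that, for every admissible $\lambda$ at level $K$, the map $f$ lifts to $Sh^\tau_K$.*

Lift $f$ to a map $\tilde f:\tilde Y\to Sh^\tau$ on the universal cover, with monodromy group $\Pi\subset K_1$. We must show that $\Pi\subset K$.

Fix one of the two planes $P=L_1\oplus L_2$, and write $S_i=S(L_i)$. Consider the one-forms on $\tilde Y$
$$\alpha_i(\varphi)=c_{L_i}\tilde f^*\theta^\tau_\varphi\quad(\varphi\in S_i),\qquad b_i(\varphi)=\lambda\theta_\varphi\quad(\varphi\in S_i^K).$$
Both $\alpha_1\wedge\alpha_2$ and $b_1\wedge b_2$ are invariant under $SU(P)(F)$, the second as long as both vectors lie in $S_1^K\otimes S_2^K$.

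We allow a *twist at a prime $\ell\nmid D$*. This replaces $\alpha_i$ by $\alpha_i\circ\beta_i$, where $\beta_i\in GL(S_i[\ell]_\ell)$ and $\beta_1\otimes\beta_2$ commutes with $SU(P)(\mathbb Z_\ell)$. The twisted forms are defined on vectors whose $\ell$-component lies in $S_i[\ell]_\ell$. Their product is still invariant under the elements of $SU(P)(F)$ that are integral at $\ell$.

Let $g\in SU(P)(F)$ be integral outside $\mathcal P$. Choose $d$, with prime factors in $\mathcal P$, such that $d\Lambda^2\subset g\Lambda^2$. Choose a nonzero $\psi\in g\,(S_1[1]\otimes S_2[1])_{\mathcal P}$. Let $Q_i\subset S_i[d]_{\mathcal P}$ be the smallest subspaces with $\psi\in Q_1\otimes Q_2$.

The vector $\psi$ is fixed by $K_1$ and by the translations by $g\Lambda^2$. So $Q_i$ is stable under $K_1$ and under the translations by the projection $\mathrm{pr}_i(g\Lambda^2)_{\mathcal P}$.

**Lemma 5.5.** *Let $k\ge Cd$ be prime to $\mathcal P$, and suppose that $K$ fixes $S_i[k]$ and $S_i[k]^{\mathcal P}\otimes Q_i$. Suppose that $b_i=\alpha_i$ on $S_i[k]$, possibly after a twist at a prime dividing $k$ exactly once, and that $\Pi$ fixes $S_i[k]$. Then there are $\beta_i'\in GL(Q_i)$ with*
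$$b_i=\alpha_i\circ(1\otimes\beta'_i)\quad\text{on }S_i[k]^{\mathcal P}\otimes Q_i,$$
*and $\Pi$ acts trivially on $Q_i$.*

*Proof.* For $\varphi\in(S_1[k]\otimes S_2[k])^{\mathcal P}$, the vector $g^{-1}(\varphi\otimes\psi)$ lies in $S_1[k]\otimes S_2[k]$. Hence
$$(b_1\wedge b_2)(\varphi\otimes\psi)=(\alpha_1\wedge\alpha_2)(\varphi\otimes\psi).\tag{5.1}$$

Take two tangent vectors to $\tilde Y$ with independent images under $d\tilde f$. Evaluating $\alpha_i$ and $b_i$ on them gives two maps $\iota_i,\iota_i':Q_i\otimes\mathbb C^2\to(S_i[k]^{\mathcal P})^*$. By Lemma 5.1, $\iota_i$ is injective.

Let $\epsilon$ span $\Lambda^2\mathbb C^2$. Equation (5.1) says that $\iota_1\otimes\iota_2$ and $\iota_1'\otimes\iota_2'$ agree on the nondegenerate tensor $\psi\otimes\epsilon$. Therefore $\iota_i'$ is injective and has the same image as $\iota_i$.

So on an open subset of $\tilde Y$ we can write $b_i=\sum_j(\theta^\tau\circ(1\otimes\eta_j))\circ h_j$. Here $(\eta_j)$ is a basis of $\mathrm{End}\,Q_i$, the $h_j$ are holomorphic bundle maps, and $\theta^\tau$ includes the twist. Lemmas 5.1 and 5.2 show that each $h_j$ is a constant multiple of $d\tilde f$. This gives $\beta'_i$, on all of $\tilde Y$ by analytic continuation. It is invertible because $\iota'_i$ is injective.

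Thus all the forms $\alpha_i(\varphi)$ with $\varphi\in S_i[k]^{\mathcal P}\otimes Q_i$ descend to $Y$. An element of $\Pi$ acts on this space as $1\otimes\kappa$, and $\alpha_i\circ(1\otimes\kappa)=\alpha_i$. Since $\iota_i$ is injective, $\kappa=1$. ∎

*Proof of Proposition 5.4.* **Large primes.** Fix $s$, and suppose that $K$ fixes $S_i[k_0\ell_r\ell_{r+1}]$ for all $r<s$. We prove the following statement by induction on $r\le s$.

> There is a twist at $\ell_r$, equal to the identity on the line $S_i[1]_{\ell_r}$, after which $b_i=\alpha_i$ on $S_i[k_0\ell_r]$. Moreover $\Pi$ fixes $S_i[k_0\ell_r]$.

For $r=0$, with no twist, this is Proposition 5.3. Assume it for $r$, and make the twist. Put $k=k_0\ell_r$ and $\ell=\ell_{r+1}$. Write $P=\langle1,t\rangle$ and $\ell=u^2+tv^2$. Take $\mathcal P=\{\ell\}$, $d=\ell$ and
$$g=\frac1\ell\begin{pmatrix}u^2-tv^2&-2tuv\\2uv&u^2-tv^2\end{pmatrix}.$$
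The entries of $\ell g$ are units at $\ell$, so $\mathrm{pr}_i(g\Lambda^2)_\ell=\ell^{-1}\Lambda_\ell$. The translations by this lattice act irreducibly on $S_i[\ell]_\ell$. Hence $Q_i=S_i[\ell]_\ell$.

Lemma 5.5 gives $\beta_i'$, and shows that $\Pi$ fixes $S_i[k\ell]$. Since $b_i=\alpha_i$ on $S_i[k]$, Lemma 5.1 shows that $\beta_i'$ is the identity on $S_i[1]_\ell$.

Put $\beta'=\beta_1'\otimes\beta_2'$, and let $\gamma\in\Gamma$. The invariance of $b_1\wedge b_2$ and of $\alpha_1\wedge\alpha_2$ gives
$$(\alpha_1\wedge\alpha_2)\circ\big(1\otimes(\gamma_\ell^{-1}\beta'\gamma_\ell-\beta')\big)=0\quad\text{on }S_1[k\ell/D]\otimes S_2[k\ell/D].$$
As $k/D\ge C\ell$, Lemma 5.1 shows that $\beta'$ commutes with $\gamma_\ell$. It therefore commutes with $SU(P)(\mathbb Z_\ell)$, and defines a twist at $\ell$. The old twist is trivial on $S_i[k_0\ell]$, so the induction is complete.

**The remaining primes.** Shrink $K'$ so that it is a product of local groups. Divide the finitely many primes with $K'_p\ne K_{1,p}$ between the two planes, so that each plane $P$ is isotropic above its own set $\mathcal P$.

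The elements of $SU(P)(F)$ integral outside $\mathcal P$ form a cocompact subgroup of $SU(P)(\mathbb Q_{\mathcal P})$, and every local factor of this group is noncompact. So we can choose $g$ such that $\Lambda'=\mathrm{pr}_1(g\Lambda^2)_{\mathcal P}$ contains any given lattice.

Suppose that $\kappa\in K_{1,\mathcal P}$ acts trivially on $Q_1$. For $w\in\Lambda'$, the translations by $\kappa w$ and by $w$ agree on $Q_1$. So the translation by $\kappa w-w$ is a scalar on $Q_1$, and commutes there with the translations by $\Lambda'$. Thus $(\kappa-1)\Lambda'\subset\Lambda'^\vee$. For $\Lambda'$ large enough this forces $\kappa\in K'_{\mathcal P}$.

Fix such a $g$ for each plane. Then fix $s$ with $\ell_s\notin\mathcal P$ and $\ell_s\ge Cd$ for both planes. Define $K$ to be the subgroup of $K_1$ that acts trivially on all the $Q_i$ just chosen and on all $S_i[k_0\ell_r\ell_{r+1}]$ with $r<s$. This group does not depend on $Y$ or $\lambda$, and it is contained in $K'$.

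By the first step, $\Pi$ fixes the spaces $S_i[k_0\ell_r\ell_{r+1}]$. Lemma 5.5 with $k=\ell_s$ then shows that $\Pi$ fixes the $Q_i$. Hence $\Pi\subset K$. ∎

### 5.4. Proof of Theorem 1.2

Galois conjugate varieties have isomorphic $\ell$-adic cohomology algebras, and hence isomorphic complex ones. For the converse, take $K$ as in Proposition 5.4, and identify $H^*(Y,\mathbb C)$ with $H^*(X,\mathbb C)$. Then $Y$ is connected of dimension $n$.

*Comparing the Hodge decompositions.* Let $t\in\mathbb C^\times$ act on $H^{p,q}$ by $t^p$. The two Hodge decompositions give cocharacters $\mu_X$ and $\mu_Y$ of the algebraic group of automorphisms of this graded algebra. Its maximal tori are conjugate. So, after changing the identification, we may assume that $\mu_X$ and $\mu_Y$ commute.

Each $\mu_Y(t)$ then preserves $H^0(X,\Omega^1)$, and is an admissible map from this space to itself. Proposition 5.3 gives maps $f_t:X\to\bigsqcup Sh^\tau_{K_1}$. They have rank $n$, because some product of $n$ forms $\theta_\varphi$ with $\varphi\in S[k_0]$ is nonzero. There are only finitely many such maps [KO], so $f_t=f_{t'}$ for some $t\ne t'$.

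Therefore, for each of the two lines, $\mu_Y(t/t')$ is a scalar on the forms $\theta_\varphi$ with $\varphi\in S[k_0]$. On $Y$ these classes are thus all of type $(1,0)$ or all of type $(0,1)$. The type is the same for both lines. Indeed, by (2.2) and the choice of $D$, some nonzero two-form is a sum of products of such forms for either line. Replacing $Y$ by $\overline Y$ if necessary, we may assume that the type is $(1,0)$.

*The map.* Let $\lambda$ send a holomorphic one-form on $X$ to its $(1,0)$-component on $Y$. It is admissible. Propositions 5.3 and 5.4 give a holomorphic map $f:Y\to X'$ of rank $n$, where $X'$ is a component of $Sh^\tau_K$.

By paragraph 1 of Section 2, $X'$ is a Galois conjugate of $X$. So $X'$ and $Y$ have the same Betti numbers. The map $f^*$ is injective because $f$ has nonzero degree, and it is therefore bijective. In particular a Kähler class of $Y$ is a pull-back, so $f$ is finite.

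*The degree.* The trace splits the perverse sheaf $f_*\mathbb C_Y[n]$ as $\mathbb C_{X'}[n]\oplus\mathcal M$, and all the cohomology of $\mathcal M$ vanishes. By Kashiwara's index theorem [Kas], the Euler characteristic of $\mathcal M$ is the intersection number of the zero section of $T^*X'$ with the characteristic cycle of $\mathcal M$. This cycle is effective and conic.

The bundle $T^*X'$ is ample, so this number is positive unless the cycle is zero [FL]. Hence $\mathcal M=0$. So $f$ is finite of degree one, and $Y\cong X'$. ∎
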